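# THE MUMFORD–TATE CONJECTURE FOR MODULI POINTS OF LARGE DEGREE

Claude

*Autonomous unpublished manuscript*

Introduction
§1. Hodge–Tate periods and algebraic functions
§2. An auxiliary polynomial
§3. Monodromy
§4. Proofs of the main theorems
References

## Introduction

**0.1.** Let $A$ be an abelian variety over $\overline{\mathbb Q}\subset\mathbb C$, with Mumford–Tate group $G_A$. For a prime $\ell$, let $H_{A,\ell}$ be the identity component of the Zariski closure of the Galois image on the $\ell$-adic Tate module of a model of $A$ over a number field. One has $H_{A,\ell}\subset G_A\otimes\mathbb Q_\ell$ by Deligne [10]. The Mumford–Tate conjecture says that the two groups are equal.

Serre–Tate theory gives a local picture of this question. At an ordinary point, a Shimura subvariety is linear in the Serre–Tate coordinates (Noot [19]). Moonen [18] extended the theory of these coordinates to the $\mu$-ordinary locus of moduli spaces of PEL type. In this picture, an invariant tensor on the Tate module restricts the position of the slope filtration of $A[p^\infty]$. For arbitrary reduction it restricts the position of the Hodge–Tate filtration.

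A Galois invariant tensor imposes this restriction whether or not it is a Hodge class, and it does so at *every* place above $p$. We turn these local restrictions into global equations of controlled degree.

**0.2.** *The main result.* We write $h_F$ for the stable Faltings height.

*Theorem A. — For every $g$ there is a constant $C$ with the following property. Let $h\ge1$. Consider the principally polarized abelian varieties $A$ of dimension $g$ over $\overline{\mathbb Q}$ such that $h_F(A)\le h$, the group $G_A^{\rm ad}$ is $\mathbb Q$-simple, and the Mumford–Tate conjecture fails for $A$. They lie in a Galois stable set of at most $e^{Ch}$ isomorphism classes.*

*Corollary. — Let $A$ be principally polarized of dimension $g$, with $G_A^{\rm ad}$ simple over $\mathbb Q$. If its field of moduli has degree greater than $\exp\big(C\max(1,h_F(A))\big)$, then the Mumford–Tate conjecture is true for $A$.*

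The hypothesis on $G_A$ holds if $\operatorname{End}(A)=\mathbb Z$. There is no condition on $g$, on the Dynkin type, on the representation, or on the reduction of $A$. In particular, the dimensions $g=4,10,16,\dots$ that are excluded in Pink's theorem [20] are covered.

**0.3.** *Families.* Let $B\subset\mathbb A^m_{\mathbb Q}$ be a smooth irreducible closed subvariety. It need not be geometrically irreducible, so varieties over any number field are included. Let $\mathcal A\to B$ be an abelian scheme. A point $y\in B(\overline{\mathbb Q})$ is *exceptional* if the Galois image on $T_\ell\mathcal A_y$ is not open in the image of $\pi_1(B)$. This notion does not depend on $\ell$ ([13], [5]). Every point where the Mumford–Tate group drops is exceptional.

*Theorem B. — There is a constant $C$, depending only on $\mathcal A\to B\subset\mathbb A^m$, such that for every $h\ge1$ the exceptional points of logarithmic Weil height at most $h$ lie on a hypersurface over $\mathbb Q$ of degree at most $e^{Ch}$ that does not contain $B$.*

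*Corollary. — If $B$ is a curve, there are at most $e^{Ch}$ exceptional points of height at most $h$, all degrees taken together. An exceptional point $y$ therefore has height at least $C^{-1}\log[\mathbb Q(y):\mathbb Q]-1$.*

These bounds have the correct shape; see 4.3.1.

**0.4.** *Earlier work.* Cadoret and Tamagawa [6] proved that a curve has only finitely many exceptional points of bounded *degree*. Masser [16] bounded the points of bounded degree and height at which the endomorphism ring grows. Baldi, Binyamini and Urbanik [2] produce dense sets of fibres that satisfy the Mumford–Tate conjecture, in certain families that need not be abelian. In Theorems A and B the degree is not restricted.

Lower bounds for the height are known for particular kinds of exceptional points. See Colmez [8] and Mocz [17] for CM points, and Szpiro and Ullmo [25] for isogeny classes of elliptic curves. Those results use formulas for the height. For a hypothetical counterexample to the Mumford–Tate conjecture there is no such formula, and no special subvariety that accounts for its Galois group.

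**0.5.** *The method.* Coleman's formula [7] for the Hodge–Tate map shows that, modulo $N=p^n$, this map is given by algebraic functions on the cover of level $N$. Their growth at infinity does not depend on $N$. Approximations of this kind are also the basis of Scholze's substitutes for the Hasse invariant [22].

A Tate tensor at $y$ thus gives a function $\sigma$ that is $p$-adically small at all conjugates of a lift of $y$. If the tensor is not monodromy invariant, then $\sigma$ is *not* small on a fixed proportion of the points in a reference fibre. A comparison of Galois stable data with generic filtrations also appears in Lawrence and Venkatesh [15].

The box principle now gives a function with small integral coefficients that is congruent to a multiple of a high power of $\sigma$. By the product formula it vanishes at $y$, as soon as $\log N$ exceeds a constant multiple of the height. This proves Theorem B.

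For Theorem A we repeat the construction on the hypersurface just found, and continue down to dimension $0$. The difficulty is that we have no adequate control of the $p$-adic monodromy of the successive subvarieties at a fixed prime. We therefore take $N=p$ and change the prime at each step. A count of wall crossings (3.2.1) shows that a suitable prime of polynomial size exists.

**0.6.** *What is not proved.* We do not obtain the Mumford–Tate conjecture itself. The corollary of Theorem A says nothing about an abelian variety defined over $\mathbb Q$. For principally polarized varieties with $\operatorname{End}(A)=\mathbb Z$, the conjecture is equivalent to the number of counterexamples being $o(e^{(g+1)h})$; see 4.3.2. So Theorem A reduces this case to the value of an exponent, but the exponent that our proof gives is far too large.

**0.7.** *Notation.* For a place $v$ of $\mathbb Q$, let $\mathbb C_v$ be the completed algebraic closure of $\mathbb Q_v$. The ring of integers of $\mathbb C_p$ is $O$. For a tuple $x$ we put $|x|_v=\max|x_i|_v$ and $\|x\|_v=\max(1,|x|_v)$. We omit the index if $v=p$. For a positive integer $D$ we put $D_\infty=D$, and $D_v=|D|_v^{-1}$ for finite $v$.

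The embeddings $\iota\colon\overline{\mathbb Q}\to\mathbb C_v$ form a torsor under $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$, which we give its invariant probability measure. The Weil height is
$$\operatorname{ht}(x)=\sum_v\int\log\|\iota x\|_v\,d\iota.$$

The *size* of an integral polynomial is the maximum of its degree and the logarithms of the absolute values of its coefficients. The letter $C$ denotes constants that may change from line to line. They depend only on the data in 1.1.1, and on the parameters $c$ and $K$ where these occur.

## §1. Hodge–Tate periods and algebraic functions

### 1.1. Level covers

**1.1.1.** *Situation.* — Let $B\subset\mathbb A^m_{\mathbb Q}$ be as in 0.3, with coordinates $x$. Let $\mathcal A\to B$ be an abelian scheme of relative dimension $g\geq1$, and let
$$0\to\omega\to E\to\mathcal A\to0$$
be its universal vector extension. We assume that the vector bundle $\omega$ is trivial, and we fix a basis.

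Fix a symmetric rigidified line bundle $L$ on $\mathcal A$, with sections $\xi_\alpha$ that embed $\mathcal A$ in a projective space over $B$. The open set $U_\alpha=\{\xi_\alpha\ne0\}$ is affine. Its coordinate ring is generated by $x$ and the ratios $\xi_\beta/\xi_\alpha$. Choose sections $e_\alpha\colon U_\alpha\to E$. For $k$ large, the following functions are regular:

(a) $(\xi_\alpha/\xi_\beta)^k(e_\alpha-e_\beta)$, on $U_\beta$;

(b) $e_\alpha(a)+e_\beta(a')-e_\gamma(a'')$, on the closed subvariety $a+a'=a''$ of $U_\alpha\times_BU_\beta\times_BU_\gamma$;

(c) $\xi_\beta(a')/\xi_\alpha(a)^4$ and its inverse, on the closed subvariety $a'=2a$ of $U_\alpha\times_BU_\beta$.

In (c) we use $[2]^*L\cong L^4$. Write these functions as polynomials in $x$ and the ratios. Fix $k\ge1$ so large that they have degree at most $k$ in $x$. Fix a positive integer $D_0$ such that all these data extend over the closure of $B$ in $\mathbb A^m_{\mathbb Z[1/D_0]}$. We shall replace $D_0$ by a multiple twice.

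**1.1.2.** If $\tau\in\mathcal A_b[N]$, then $[N]^*L\cong L^{N^2}$ trivializes $L_\tau^{N^2}$. Let $B_N\to B$ be the scheme that parametrizes a basis $\tau_1,\dots,\tau_{2g}$ of $\mathcal A[N]$ together with vectors $\epsilon_i\in L_{\tau_i}$ such that $\epsilon_i^{N^2}=1$. It is finite étale over $B$, of degree at most $N^C$. The regular functions
$$\vartheta_{\alpha,i}=\xi_\alpha(\tau_i)/\epsilon_i,$$
together with $x$, separate the geometric points of $B_N$.

**1.1.3.** *Lemma. — After replacing $D_0$ by a multiple, we have for all $N$, $v$ and $i$*
$$\big(D_{0,v}\|x\|_v^k\big)^{-1}\le\max_\alpha|\vartheta_{\alpha,i}|_v\le D_{0,v}\|x\|_v^k\qquad\text{on }B_N(\mathbb C_v).$$

*Proof.* Give $L$ the metric for which the largest of the $\xi_\alpha$ has norm $1$. By (c), for suitable $D_0$ the isomorphism $[2]^*L\cong L^4$ distorts this metric by a factor at most $D_{0,v}\|x\|_v^k$. By Tate's limit argument, the canonical metric differs from ours by at most the same factor.

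For the canonical metric, $[N]^*L\cong L^{N^2}$ is an isometry and the rigidification has norm $1$; see [4], §9.5. Hence $\epsilon_i$ has canonical norm $1$. ∎

### 1.2. Approximation of the Hodge–Tate map

**1.2.1.** Let $p\nmid D_0$, let $b\in B(\mathbb C_p)$, and put $\lambda=\|x(b)\|^k$. For $a\in\mathcal A_b(\mathbb C_p)$, choose $\beta$ with $|\xi_\beta(a)|$ maximal and put $\hat a=e_\beta(a)$.

By (b), the vector $\hat a+\hat a'-\widehat{a+a'}\in\omega_b$ has norm at most $\lambda$. It follows that $|\hat0|\le\lambda$, and by the ultrametric inequality that $|r\hat a-\widehat{ra}|\le\lambda$ for all integers $r\ge1$.

Let $\tau=(\tau_N)_{N=p^n}$ be an element of $T_p\mathcal A_b$. Then $N\hat\tau_N$ lies in $\omega_b$ and has norm at most $\lambda$. Also $|pN\hat\tau_{pN}-N\hat\tau_N|\le N^{-1}\lambda$. So $\theta(\tau)=\lim N\hat\tau_N$ exists, and
$$|\theta(\tau)|\le\l,\qquad|N\hat\tau_N-\theta(\tau)|\le N^{-1}\lambda.\tag{1.2.1.1}$$
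The map $\theta\colon T_p\mathcal A_b\to\omega_b$ is $\mathbb Z_p$-linear. By (a) it does not depend on the choices of $\beta$.

Put $V=\mathbb Z^{2g}$. A *frame* at $b$ is an isomorphism $\varphi\colon V\otimes\mathbb Z_p\to T_p\mathcal A_b$. We regard $\theta\varphi$ as a $g\times2g$ matrix.

**1.2.2.** We use two properties of $\theta$.

(i) Suppose that $b$ is defined over a finite extension of $\mathbb Q_p$. Then $\theta$ is Galois equivariant. Its linear extension therefore kills the summand $\mathbb C_p(1)^g$ in the Hodge–Tate decomposition
$$T_p\mathcal A_b\otimes\mathbb C_p\cong\mathbb C_p^g\oplus\mathbb C_p(1)^g.$$
The *Hodge–Tate cocharacter* is the one with weights $0$ and $1$ on these two summands.

(ii) Suppose that $\|x(b)\|=1$ and $p>2$. Then $\mathcal A_b$ has good reduction, our basis of $\omega_b$ is an integral basis, and the lifts $\hat a$ are integral. In this case $\theta$ is, up to sign, the Hodge–Tate map of the $p$-divisible group ([7]; [23], §3.5). The cokernel of its $O$-linear extension is killed by $p^{1/(p-1)}$ ([12], Thm. II.1.1). Hence the vector of maximal minors of $\theta\varphi$ satisfies
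$$|\textstyle\bigwedge^g(\theta\varphi)|\ge p^{-g/(p-1)}.\tag{1.2.2.1}$$

**1.2.3.** *Proposition. — There are an integer $k_1$ and a finite set $I$ such that, for every $N=p^n$ with $p\nmid D_0$, there exist regular functions $\Theta_\alpha$ and $g\times2g$ matrices $P_\alpha$ of regular functions on $B_N$, indexed by $\alpha\in I$, with the following properties. At every point of $B_N(\mathbb C_p)$, and for every frame $\varphi$ that lifts its level structure,*
$$|P_\alpha|\le\|x\|^{k_1},\qquad|P_\alpha-\Theta_\alpha\,\theta\varphi|\le N^{-1}\|x\|^{k_1}.$$
*If $\|x\|=1$ then $\max_\alpha|\Theta_\alpha|=1$.*

*Proof.* Let $\tilde\tau_i\colon B_N\to E$ be the unique $N$-torsion lift of $\tau_i$. By (a), the $\omega$-valued function
$$\zeta_{\alpha,i}=\vartheta_{\alpha,i}^k\cdot\big(e_\alpha(\tau_i)-\tilde\tau_i\big)$$
extends to a regular function on $B_N$. At a $\mathbb C_p$-point, again by (a), it differs from $\vartheta_{\alpha,i}^k(\hat\tau_i-\tilde\tau_i)$ by a vector of norm at most $\lambda\max_\beta|\vartheta_{\beta,i}|^k$. Moreover $N(\hat\tau_i-\tilde\tau_i)=N\hat\tau_i$.

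Let $I$ be the set of multi-indices $\alpha=(\alpha_1,\dots,\alpha_{2g})$. Put $\Theta_\alpha=\prod_i\vartheta_{\alpha_i,i}^k$, and let the $i$-th column of $P_\alpha$ be
$$N\,\zeta_{\alpha_i,i}\prod_{l\ne i}\vartheta_{\alpha_l,l}^k.$$
The assertions follow from (1.2.1.1) and 1.1.3, with $k_1=2gk^2+k$. ∎

### 1.3. The equations of a Tate tensor

**1.3.1.** Put $T_0=\operatorname{End}(V)^{\otimes2}$ and $T=\operatorname{End}(T_0)$. The trace form $\langle\ ,\ \rangle$ on $T$ is perfect and $\mathrm{GL}(V)$-invariant.

Let $P$ be a $g\times2g$ matrix of rank $g$ over $\mathbb C_p$. Choose a cocharacter of $\mathrm{GL}(V\otimes\mathbb C_p)$ with weight $1$ on $\operatorname{Ker}P$ and weight $0$ on a complement. Let $\operatorname{Fil}^i_P\subset T\otimes\mathbb C_p$ be the sum of the weight spaces of weight at least $i$. It depends only on $\operatorname{Ker}P$, and $\operatorname{Fil}^1_P=(\operatorname{Fil}^0_P)^\perp$. For $w\in T\otimes\mathbb Z_p$ define
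$$\delta(w,P)=\max\big\{|\langle a,w\rangle|:\ a\in\operatorname{Fil}^1_P\cap(T\otimes O)\big\}\in[0,1].$$
Then $\delta(w,P)=0$ if and only if $w\in\operatorname{Fil}^0_P$. For $\gamma\in\mathrm{GL}(V\otimes\mathbb Z_p)$ we have $\delta(w,P\gamma)=\delta(\gamma w,P)$.

**1.3.2.** The spaces $\operatorname{Fil}^1$ form a subbundle of the constant bundle $T$ on the Grassmannian over $\mathbb Z$. For $k_0$ large, its twist by $\mathcal O(k_0)$ is generated by finitely many sections $a_j$ that are $T$-valued forms of degree $k_0$ in the Plücker coordinates. Regarding them as polynomials in $P$, we obtain
$$\max_j|\langle a_j(P),w\rangle|=|\textstyle\bigwedge^gP|^{k_0}\,\delta(w,P).\tag{1.3.2.1}$$
If $P$ has rank less than $g$, all $a_j(P)$ vanish.

From now on we assume that $D_0$ is divisible by all primes up to $4gk_0+1$. Then (1.2.2.1) gives
$$|\textstyle\bigwedge^g(\theta\varphi)|^{k_0}\ge p^{-1/4}\qquad\text{if }\|x\|=1.\tag{1.3.2.2}$$

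**1.3.3.** Let $y\in B(\overline{\mathbb Q})$ and let $\varphi$ be a frame at $y$. We call $w\in T\otimes\mathbb Z_p$ a *Tate tensor* at $(y,\varphi)$ if it is fixed by an open subgroup of the Galois group, acting through $\varphi$. Such a tensor has Hodge–Tate weight $0$ for every embedding $\iota\colon\overline{\mathbb Q}\to\mathbb C_p$. By 1.2.2(i), at each of the points $\iota(y,\varphi)$ we have
$$\langle a_j(\theta\varphi),w\rangle=0\qquad\text{for all }j.\tag{1.3.3.1}$$

## §2. An auxiliary polynomial

### 2.1. Subvarieties of bounded size

**2.1.1.** *Definition.* — Let $Z\subset B$ be an irreducible closed subvariety over $\mathbb Q$, of dimension $d$. Let $\Delta\ge2$. We say that $Z$ has *size at most $\Delta$* if we are given linear forms $t=(t_1,\dots,t_d)$ in $x$ and a positive integer $D$ such that:

(i) the coefficients of the $t_i$ are integers of absolute value at most $\Delta$, and $\log D\le\Delta$;

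(ii) $t\colon Z\to\mathbb A^d$ is finite, of degree at most $\Delta$;

(iii) $\|x\|_v\le D_v\|t\|_v$ on $Z(\mathbb C_v)$, for every $v$.

Every $Z$ has finite size, as one sees by projecting its projective closure from a general linear space at infinity. If $d=0$, then $Z$ has at most $\Delta$ geometric points. If $p\nmid D$, then $\|x\|=\|t\|$ on $Z(\mathbb C_p)$.

**2.1.2.** *Lemma. — Suppose that $Z$ has size at most $\Delta$ and $d\ge1$. Let $Q\in\mathbb Z[t]$ be non-zero of size at most $\Delta$. Then $Z\cap\{Q=0\}$ has at most $\Delta^2$ irreducible components. Each has dimension $d-1$ and size at most $\Delta^C$.*

*Proof.* Let $s=\deg Q$. For suitable integers $0\le a_i\le\Delta$, the substitution $t_i'=t_i-a_it_d$ (for $i<d$) gives
$$Q=q_0t_d^s+q_1(t')t_d^{s-1}+\dots+q_s(t').$$
Here $q_0$ is a non-zero integer, $\deg q_i\le i$, and all $q_i$ have size at most $\Delta^C$.

The usual bound for the roots of a polynomial gives $\|t\|_v\le D'_v\|t'\|_v$ on $\{Q=0\}$, for an integer $D'$ with $\log D'\le\Delta^C$. Since $\mathbb A^d$ is normal, every geometric fibre of $t$ has at most $\Delta$ points. So the finite map $t'\colon Z\cap\{Q=0\}\to\mathbb A^{d-1}$ has at most $\Delta^2$ points in each fibre. ∎

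**2.1.3.** *The reference fibre.* Let $Z$ have size at most $\Delta$. Choose a linear form in $x$ that generates $\mathbb Q(Z)$ over $\mathbb Q(t)$. By (iii), its discriminant is a non-zero polynomial in $t$ of degree at most $\Delta^2$.

Fix a point $t_*\in\mathbb Z^d$ with $|t_*|_\infty\le\Delta^2$ at which this discriminant does not vanish. Then $Z$ is étale over a neighbourhood of $t_*$.

### 2.2. The construction

**2.2.1.** *Proposition. — Fix an integer $K\ge1$ and a number $0<c\le1$. Let $Z$ have size at most $\Delta$ and dimension $d\ge1$. Let $N=p^n$ with $n\geq1$, and let $Y$ be an irreducible component of $Z\times_BB_N$. Suppose that $\sigma\in\mathcal O(Y)$ satisfies:*

*(i) $|\sigma|\le\|t\|^K$ on $Y(\mathbb C_p)$;*

*(ii) $|\sigma|\ge N^{-1/2}$ at a proportion at least $c$ of the $\mathbb C_p$-points of $Y$ above $t_*$.*

*Then there is a non-zero $Q\in\mathbb Z[t]$, of size at most $(\Delta N)^C$, that vanishes at every $y\in Y(\overline{\mathbb Q})$ for which*
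$$|\sigma(\iota y)|\le N^{-1}\|t(\iota y)\|^K\ \text{ for all }\iota\colon\overline{\mathbb Q}\to\mathbb C_p,\qquad1+\operatorname{ht}(t(y))\le C^{-1}\log N.\tag{2.2.1.1}$$

We divide the proof into three steps.

**2.2.2.** *Step 1: a free module of functions.* Let $\nu\le\Delta N^C$ be the degree of $Y$ over $\mathbb A^d$. The fibre above $t_*$ consists of $\nu$ distinct geometric points. Choose a linear combination $u$ of the $x_i$ and the $\vartheta_{\alpha,i}$, with integral coefficients between $0$ and $\nu^2$, that separates these points.

By 1.1.3 and 2.1.1(iii), we have $|u|_v\le D_{1,v}\|t\|_v^k$ for an integer $D_1$ with $\log D_1\le(\Delta N)^C$. Replace $u$ by $D_1u$. Then
$$|u|_v\le\|t\|_v^k\ \text{ for finite }v,\qquad|u|_\infty\le D_1^2\|t\|_\infty^k.$$

Traces and norms of regular functions on $Y$ are polynomials in $t$. A polynomial that is bounded by $M\|t\|_v^s$ on $\mathbb C_v^d$ has degree at most $s$, and its coefficients have absolute value at most $M$. It follows that the minimal polynomial of $u$ is monic of degree $\nu$ over $\mathbb Z[t]$, with size at most $(\Delta N)^C$. Its discriminant $\mathfrak d\in\mathbb Z[t]$ has size at most $(\Delta N)^C$, and $\mathfrak d(t_*)\ne0$. In particular $\operatorname{ord}_p\mathfrak d(t_*)\le(\Delta N)^C$.

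Put
$$R=\bigoplus_{i<\nu}\mathbb Z[t]\,u^i\ \subset\ \mathcal O(Y).$$
Let $R_\kappa$ be the subgroup of elements whose coefficients have degree at most $\kappa$. Its rank is $\rho(\kappa)=\nu\binom{\kappa+d}{d}$.

For $j\ge1$, let $\Psi(t)$ be the matrix of multiplication by $\mathfrak d\sigma^j$ in the basis $(u^i)$. It is the product of the adjugate of $\big(\operatorname{Tr}u^{i+l}\big)$ with the matrix $\big(\operatorname{Tr}\sigma^ju^{i+l}\big)$. By (i), its entries are polynomials with $p$-integral coefficients, of degree at most $jK+(\Delta N)^C$.

We can therefore choose an integer $r$ with $\nu\le r\le(\Delta N)^C$, independent of $j$, such that

- the entries of $\Psi$ have degree at most $jK+r$;
- $\deg\mathfrak d\le r$ and $\operatorname{ord}_p\mathfrak d(t_*)\le r$;
- for $i<\nu$ we have $|u^i|_v\le\|t\|_v^r$ at finite places, and $|u^i|_\infty\le e^r\|t\|_\infty^r$.

Now take
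$$j=4r,\qquad\kappa'=jK+r,\qquad\kappa=2\kappa'.$$

**2.2.3.** *Step 2: the cokernel.* We claim that the cokernel of
$$\Psi\colon R_{\kappa'}/N^jR_{\kappa'}\longrightarrow R_\kappa/N^jR_\kappa$$
has length at most $(1-\eta)\,nj\,\rho(\kappa)$, where $\eta=2^{-d-2}c$.

First consider $\Psi(t_*)$. Its eigenvalues are the numbers $\mathfrak d(t_*)\sigma(z)^j$, for $z$ above $t_*$. By (ii) there are $l\ge c\nu$ eigenvalues with valuation at most $r+nj/2\le3nj/4$. Their product is an eigenvalue of $\bigwedge^l\Psi(t_*)$. So some $l\times l$ minor has valuation at most $3njl/4$.

Thus the sum of the $l$ smallest exponents of the elementary divisors of $\Psi(t_*)$ is at most $3njl/4$. The cokernel of $\Psi(t_*)$ modulo $N^j$ therefore has length at most
$$(\nu-l)nj+\tfrac34njl\ \le\ (1-c/4)\,nj\,\nu.$$

Next compose $\Psi$ with the surjection $R_\kappa\to R/(t-t_*)^{\kappa'+1}R$, whose kernel has rank $\rho(\kappa)-\rho(\kappa')$. On both sides use the monomials in $t-t_*$, ordered by degree. The composite is then a square block triangular matrix, and all its diagonal blocks equal $\Psi(t_*)$. The length of a cokernel is subadditive for such matrices. So the length we want is at most
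$$nj\big(\rho(\kappa)-\rho(\kappa')\big)+(1-c/4)\,nj\,\rho(\kappa').$$
Since $\rho(\kappa')\ge2^{-d}\rho(\kappa)$, the claim follows.

**2.2.4.** *Step 3: the product formula.* By Step 2 and the box principle, there is a non-zero $f\in R_\kappa$, with coefficients of absolute value at most $N^{(1-\eta)j}$, such that
$$f=\mathfrak d\sigma^jf_1+N^jf_2,\qquad f_1\in R_{\kappa'}\otimes\mathbb Z_p,\quad f_2\in R_\kappa\otimes\mathbb Z_p.$$
Let $y$ satisfy (2.2.1.1). For every embedding $\iota$ into $\mathbb C_v$ we have
$$|f(\iota y)|_v\le\|t(\iota y)\|_v^{\kappa+r}\cdot\begin{cases}N^{-j}&\text{if }v=p,\\ \rho(\kappa)\,e^rN^{(1-\eta)j}&\text{if }v=\infty,\\ 1&\text{otherwise.}\end{cases}$$
If $f(y)\ne0$, the product formula gives
$$\eta j\log N\le\log\rho(\kappa)+r+(\kappa+r)\operatorname{ht}(t(y)).$$
Here $\kappa+r\le3Kj$ and $\log\rho(\kappa)+r\le Cj$. If the constant in (2.2.1.1) is large enough, this is impossible. Hence $f(y)=0$.

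Let $Q\in\mathbb Z[t]$ be the norm of $f$. It is non-zero because $Y$ is integral. It is a multiple of $f$ in $R$, and its size is at most $(\Delta N)^C$. This proves 2.2.1. ∎

### 2.3. Application to Tate tensors

**2.3.1.** Let $Z$ have size at most $\Delta$ and positive dimension, and let $Z'$ be its normalization. Let $p\nmid D_0D$. The frames form a pro-étale $\mathrm{GL}(V\otimes\mathbb Z_p)$-torsor over $Z'$. By a *tower* we mean a connected component $\mathcal Z$ of this torsor, as a scheme over $\mathbb Q$.

Let $\Omega(\mathcal Z)$ be the set of $\mathbb C_p$-points of $\mathcal Z$ above $t_*$. We give it the limit of the uniform probability measures at the finite levels. At these points $\|x\|=1$, so $\theta\varphi$ has rank $g$. Thus each $w\in T\otimes\mathbb Z_p$ defines a continuous function $\delta_w=\delta(w,\theta\varphi)$ on $\Omega(\mathcal Z)$.

**2.3.2.** *Definition.* — Let $N=p^n$ with $n\geq1$. A point $y\in Z(\overline{\mathbb Q})$ is *$(N,c)$-constrained* if it has a lift $(y',\varphi)$ to a tower $\mathcal Z$, and a Tate tensor $w$ at $(y,\varphi)$, such that $\delta_w\ge N^{-1/4}$ on a subset of $\Omega(\mathcal Z)$ of measure at least $c$.

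**2.3.3.** *Theorem. — In the situation of 2.3.1 there is a non-zero $Q\in\mathbb Z[t]$, of size at most $(\Delta N)^C$, that vanishes at all $(N,c)$-constrained points $y$ with*
$$\operatorname{ht}(x(y))+\log\Delta\le C^{-1}\log N.$$

*Proof.* Let $y',\varphi,\mathcal Z,w$ be as in the definition. The image of $\mathcal Z$ at level $N$ is a connected finite étale cover $Z_N$ of $Z'$. Choose a connected component $Y'$ of $Z'\times_BB_N$ above $Z_N$. Choose a point $\tilde y\in Y'(\overline{\mathbb Q})$ above $(y',\varphi\bmod N)$. The image $Y$ of $Y'$ is an irreducible component of $Z\times_BB_N$. It has the same fibre above $t_*$ as $Y'$.

Choose $w_0\in T$ with coordinates in $[0,N)$ and $w_0\equiv w\pmod N$. Put
$$\sigma_{\alpha,j}=\langle a_j(P_\alpha),w_0\rangle\in\mathcal O(Y),\qquad K=gk_0k_1.$$
By 1.2.3, at every $\mathbb C_p$-point of $Y$ and for every frame $\psi$ that lifts its level structure,
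$$|\sigma_{\alpha,j}|\le\|t\|^K,\qquad\big|\sigma_{\alpha,j}-\Theta_\alpha^{gk_0}\langle a_j(\theta\psi),w\rangle\big|\le N^{-1}\|t\|^K.\tag{2.3.3.1}$$
By (1.3.3.1), the point $\tilde y$ satisfies the first condition of (2.2.1.1) for each $\sigma_{\alpha,j}$. It satisfies the second because $\operatorname{ht}(t(y))\le\operatorname{ht}(x(y))+\log(m\Delta)$.

The map $Y'\to Z_N$ has constant degree. So a proportion at least $c$ of the points of $Y$ above $t_*$ have a frame $\psi$ with $\delta(w,\theta\psi)\ge N^{-1/4}$. At such a point, 1.2.3, (1.3.2.1) and (1.3.2.2) give indices $\alpha$ and $j$ with
$$\big|\Theta_\alpha^{gk_0}\langle a_j(\theta\psi),w\rangle\big|\ge p^{-1/4}N^{-1/4}\ge N^{-1/2}.$$
By (2.3.3.1) we then have $|\sigma_{\alpha,j}|\ge N^{-1/2}$.

The number of pairs $(\alpha,j)$ is bounded. So one of the $\sigma_{\alpha,j}$ satisfies 2.2.1(ii), with $c$ replaced by a fixed multiple of it. Proposition 2.2.1 gives a polynomial that vanishes at $y$ and depends only on $(Y,w_0,\alpha,j)$. There are at most $N^C$ such quadruples. Take the product over those that occur. ∎

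## §3. Monodromy

### 3.1. Hodge–Tate cocharacters

**3.1.1.** Let $Z'$ be as in 2.3.1, and let $z\in Z'(\overline{\mathbb Q})$. Let $\Gamma_z\subset\mathrm{GL}(H_1(\mathcal A_z,\mathbb Z))$ be the monodromy group of the component of $Z'(\mathbb C)$ through $z$. Let $M_z$ be the identity component of its Zariski closure over $\mathbb Q$, and let $\mathfrak m_z=\operatorname{Lie}M_z$.

The group $M_z$ is semisimple and is normalized by $G_{\mathcal A_z}$ ([9], [1]). To apply these references, pass to a resolution of $Z'$; this does not change the monodromy group. We obtain homomorphisms
$$H_{\mathcal A_z,p}\hookrightarrow G_{\mathcal A_z}\otimes\mathbb Q_p\longrightarrow M_z^{\rm ad}\otimes\mathbb Q_p.\tag{3.1.1.1}$$
The first group is reductive by Faltings [11].

We also use the following consequence of the theorem of Blasius and Wintenberger that Hodge classes on abelian varieties are de Rham [3]. Let $\mu$ be a cocharacter of $G_{\mathcal A_z}$ over $\overline{\mathbb Q}$ in the conjugacy class of the Hodge cocharacter. Then the Hodge–Tate cocharacter $\mu_\iota$ at $\iota z$ takes values in $G_{\mathcal A_z}\otimes\mathbb C_p$ and is conjugate to $\iota(\mu)$.

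**3.1.2.** *Lemma. — Let $\mathfrak a$ be a simple ideal of the $\mathbb Q_p$-Lie algebra $\mathfrak m_z\otimes\mathbb Q_p$. The set of $\iota$ for which $\mu_\iota$ acts non-trivially on $\mathfrak a\otimes\mathbb C_p$ has measure at least $1/\dim M_z$.*

*Proof.* Let $\mathfrak b$ be the $\mathbb Q$-simple ideal of $\mathfrak m_z$ with $\mathfrak a\subset\mathfrak b\otimes\mathbb Q_p$. It is a Hodge substructure of $\operatorname{End}H_1(\mathcal A_z,\mathbb Q)$.

Suppose that $\mu$ acts trivially on $\mathfrak b$. Then $\mathfrak b$ is of type $(0,0)$, so the polarization is definite on it. The group $\Gamma_z\cap M_z(\mathbb Q)$ preserves both a lattice and this form. It therefore acts on $\mathfrak b$ through a finite group, which contradicts its density in $M_z$.

So $\mu$ acts non-trivially on some simple ideal $\mathfrak b_1$ of $\mathfrak b\otimes\overline{\mathbb Q}$. The Galois group permutes these simple ideals transitively. Hence $\iota(\mathfrak b_1)\subset\mathfrak a\otimes\mathbb C_p$ for a set of $\iota$ of measure at least $1/\dim M_z$. ∎

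### 3.2. Monodromy modulo $p$

**3.2.1.** *Lemma. — Let $Z$ have size at most $\Delta$ and positive dimension. In a suitable integral basis, each $\Gamma_z$ is generated by matrices with entries of absolute value at most $\exp(\Delta^C)$.*

*Proof.* Fix a finite covering of $B(\mathbb C)$ by semi-algebraic open sets, with a trivialization of the integral homology of $\mathcal A$ on each of them. The intersections have finitely many connected components. So only finitely many transition matrices occur. Fix also finitely many real polynomials whose signs describe these open sets.

Let $Z^0$ be a component of $Z'(\mathbb C)$. Let $U\subset\mathbb C^d$ be the complement of the discriminant in 2.1.3, and let $\Lambda$ be a general line. By the Zariski–Lefschetz theorem, $\pi_1(\Lambda\cap U)\to\pi_1(U)$ is surjective. Hence the preimage $X$ of $\Lambda\cap U$ in $Z^0$ is connected. As $Z^0$ is normal, $\pi_1(X)\to\pi_1(Z^0)$ is surjective.

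The group $\pi_1(\Lambda\cap U)$ is generated by triangular loops, and $X$ is an unramified covering of degree at most $\Delta$. By Schreier's lemma, $\pi_1(X)$ is generated by loops that consist of at most $6\Delta$ arcs, each of which lifts a line segment.

Let $s\mapsto x(s)$ be the image in $B(\mathbb C)$ of such an arc, with $s$ a real linear parameter on the segment. Let $F$ be one of the fixed real polynomials. The function $F(x(s),\overline{x(s)})$ is algebraic of degree at most $\Delta^2$ over $\mathbb C(s)$, and it is integral over $\mathbb C[s]$. By 2.1.1(iii), all its branches are $O(|s|^{\deg F})$. So either it vanishes identically, or its norm is a non-zero polynomial of degree at most $\Delta^2\deg F$.

The arc is therefore a union of at most $C\Delta^2$ points and intervals, each contained in one open set of the covering. It follows that each of our generators is a product of at most $C\Delta^3$ transition matrices. ∎

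**3.2.2.** Identify $H_1(\mathcal A_z,\mathbb Z)$ with $V$, and write $\Gamma=\Gamma_z$. Let
$$\mathcal R_0\subset\operatorname{End}(T_0)=T,\qquad\mathcal R\subset\operatorname{End}(T)$$
be the images of the group ring $\mathbb Z[\Gamma]$. They are orders in semisimple $\mathbb Q$-algebras. So the trace forms coming from their actions on $T_0$ and on $T$ are non-degenerate.

Each of the two algebras has a $\mathbb Q$-basis consisting of words of bounded length in the generators of 3.2.1. Indeed, the span of the words of length at most $i$ increases strictly with $i$ until it is the whole algebra. Hence the discriminants of $\mathcal R_0$ and $\mathcal R$ are non-zero integers of absolute value at most $\exp(\Delta^C)$.

Let $D^\sharp$ be the absolute value of the product of these discriminants over the components of $Z'(\mathbb C)$. There are at most $\Delta$ components, so
$$\log D^\sharp\le\Delta^C.\tag{3.2.2.1}$$

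Suppose that $p\nmid D^\sharp$. Then $\langle\ ,\ \rangle$ is perfect on $\mathcal R_0\otimes\mathbb Z_p$. The ring $\mathcal R/p\mathcal R$ is semisimple, because its radical lies in the kernel of the trace form. Thus $\mathcal R\otimes\mathbb Z_p$ is a product of matrix rings over unramified extensions of $\mathbb Z_p$, and every lattice over this ring is projective.

**3.2.3.** *Proposition. — Assume that $\mathcal A[3]$ is constant on $B$. Let $Z$ have size at most $\Delta$ and positive dimension, and let $p\nmid D_0DD^\sharp$. Let $y'\in Z'(\overline{\mathbb Q})$, with image $y\in Z$. If*
$$H_{\mathcal A_y,p}\longrightarrow M_{y'}^{\rm ad}\otimes\mathbb Q_p$$
*is not surjective, then $y$ is $(p,c)$-constrained, with $c=(\operatorname{rank}T)^{-2}$.*

*Proof.* Choose a basis of $H_1(\mathcal A_y,\mathbb Z)$, and let $\varphi$ be the resulting frame. Write $\Gamma$, $M$ and $H$ for the groups at $y'$. The group $\Gamma$ is trivial modulo $3$, hence neat, hence contained in $M$.

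*Step 1: a Tate tensor.* Let $H'$ be the image of $H$ in $M^{\rm ad}\otimes\mathbb Q_p$. It is a proper reductive subgroup. The simple ideals $\mathfrak a$ of $\mathfrak m\otimes\overline{\mathbb Q}_p$ are irreducible $M$-modules, and so are the products $\mathfrak a\otimes\mathfrak a'$ for $\mathfrak a\ne\mathfrak a'$. All of them occur in $T_0\otimes\overline{\mathbb Q}_p$.

If they were all irreducible under $H'$, then $\operatorname{Lie}H'$ would surject onto each $\mathfrak a$ and each $\mathfrak a\times\mathfrak a'$. By Ribet's lemma [21] it would then be the whole Lie algebra. So one of these modules, say $S$, is reducible under $H'$.

An $H'$-equivariant projector onto a proper non-zero submodule of $S$ is a non-central element of the factor $\operatorname{End}(S)$ of $\mathcal R_0\otimes\overline{\mathbb Q}_p$. Now $H$ acts on $\mathcal R_0\otimes\mathbb Q_p\subset T\otimes\mathbb Q_p$ through $H'$. So $H$ has more invariants in this space than $M$ has.

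Let $W\subset\mathcal R_0\otimes\mathbb Z_p$ be the saturated sublattice that spans the non-trivial $M$-isotypic components. We obtain a primitive vector $w\in W$ that is a Tate tensor at $(y,\varphi)$.

*Step 2: a dual module.* The submodule of $W/pW$ generated by $w$ under $\Gamma$ is a direct summand. By 3.2.2 it lifts to a $\Gamma$-stable direct summand $W_1$ of $W$.

Let $W_2$ be a $\Gamma$-stable complement of $W_1^\perp$ in $\mathcal R_0\otimes\mathbb Z_p$. The pairing between $W_1$ and $W_2$ is perfect. Thus $W_2\otimes\mathbb Q_p$ is a non-trivial representation of $M^{\rm ad}$. Choose a simple ideal $\mathfrak a$ of $\mathfrak m\otimes\mathbb Q_p$ that acts faithfully on it.

*Step 3: the reference fibre.* Let $\mathcal Z$ be the tower through $(y',\varphi)$, and let $\mathcal Z^0$ be its geometric component through this point. Let $(z,\psi)$ be a $\overline{\mathbb Q}$-point of $\mathcal Z^0$ above $t_*$. The frame $\psi$ identifies $M\otimes\mathbb Q_p$ with $M_z\otimes\mathbb Q_p$. The points of $\mathcal Z^0$ above $z$ are the $(z,\psi\gamma)$, with $\gamma$ in the $p$-adic closure $\overline\Gamma$ of $\Gamma$.

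By 3.1.2, for a set of $\iota$ of measure at least $1/\dim M$, the cocharacter $\mu_\iota$ at $z$ acts non-trivially on $\mathfrak a\otimes\mathbb C_p$. Fix such an $\iota$. The cocharacter acts on $\mathcal R_0\otimes\mathbb C_p$ through $M^{\rm ad}$. So it preserves $W_2\otimes\mathbb C_p$, and it acts there non-trivially and with determinant $1$. It therefore has a positive weight.

Hence $W_2\otimes O$ contains a primitive vector $a\in\operatorname{Fil}^1_{\theta\psi}$. By Step 2, the function
$$\overline\Gamma\to\overline{\mathbb F}_p,\qquad\gamma\mapsto\text{the residue class of }\langle a,\gamma w\rangle$$
is not identically zero. Its left translates have no common zero, and they span a space of dimension at most $\operatorname{rank}T$. So at most $\operatorname{rank}T$ translates of its support cover $\overline\Gamma$. It follows that $\delta(w,\theta\psi\gamma)=1$ for a set of $\gamma$ of Haar measure at least $1/\operatorname{rank}T$.

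The Galois group is transitive on the geometric components of $\mathcal Z$. So the measure on $\Omega(\mathcal Z)$ is obtained by averaging over $z$, $\gamma$ and $\iota$. Since $\dim M\le\operatorname{rank}T$, we find that $\delta_w=1$ on a set of measure at least $c$. ∎

## §4. Proofs of the main theorems

### 4.1. Exceptional points in a fixed family

**4.1.1.** We prove Theorem B. We may assume that $\dim B>0$. We may also replace $B$ by a principal open subset $\{F\ne0\}$, adding the coordinate $1/F$. This does not change the monodromy group, and it changes heights and degrees at most linearly. So we can assume that we are in situation 1.1.1.

Take $Z=B$, which has some fixed size $\Delta$. Fix a prime $p\nmid D_0D$ and a tower $\mathcal Z$. Let $\Pi\subset\mathrm{GL}(V\otimes\mathbb Z_p)$ be the Galois group of $\mathcal Z\to B$.

The Lie algebra $\mathfrak g$ of $\Pi$ is reductive, by Faltings' theorem over finitely generated fields [11]. Put $\mathfrak s=[\mathfrak g,\mathfrak g]$. The Lie algebra $\mathfrak m$ of the geometric monodromy group is an ideal of $\mathfrak s$. Under any frame in $\mathcal Z$ it corresponds to $\mathfrak m_z\otimes\mathbb Q_p$.

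Embed $T_0$ in $T$ by left multiplication. Let
$$W\subset\mathfrak s\otimes\mathfrak s\subset T\otimes\mathbb Q_p$$
be the sum of the non-trivial $\mathfrak m$-isotypic components of $\mathfrak s\otimes\mathfrak s$. It is stable under $\Pi$.

**4.1.2.** *Lemma. — If $y$ is exceptional and $(y,\varphi)\in\mathcal Z(\overline{\mathbb Q})$, then $W$ contains a non-zero Tate tensor at $(y,\varphi)$.*

*Proof.* Let $\mathfrak h$ be the Lie algebra of the Galois image at $y$. It acts semisimply on $V\otimes\mathbb Q_p$. We have $\mathfrak h+\mathfrak m=\mathfrak g$ and $\mathfrak h\ne\mathfrak g$. The projection $\mathfrak h'$ of $\mathfrak h$ to $\mathfrak s$ is proper, since otherwise $\mathfrak h\supset\mathfrak s\supset\mathfrak m$.

If $\mathfrak h'$ is not an ideal, then it is not stable under $\mathfrak m$. In that case an $\mathfrak h$-equivariant projector onto $\mathfrak h'$ is an element of $\operatorname{End}(\mathfrak s)\cong\mathfrak s\otimes\mathfrak s$ that is not $\mathfrak m$-invariant.

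If $\mathfrak h'$ is an ideal, then $\mathfrak h$ centralizes a simple ideal of $\mathfrak m$. In that case take $X\otimes X$, for a non-zero $X$ in this simple ideal.

In both cases we have an $\mathfrak h$-invariant tensor with non-zero component in $W$. ∎

**4.1.3.** *Lemma. — There is a number $c>0$ such that, for every primitive $w\in W\cap(T\otimes\mathbb Z_p)$, we have $\delta_w\ge c$ on a subset of $\Omega(\mathcal Z)$ of measure at least $c$.*

*Proof.* Suppose that $\delta_w$ vanishes identically. Let $W'$ be the $\mathbb Q_p$-span of $\Pi w$. Then $W'\otimes\mathbb C_p\subset\operatorname{Fil}^0$ at every point of $\Omega(\mathcal Z)$.

The derivative of the Hodge–Tate cocharacter lies in $\mathfrak g\otimes\mathbb C_p$, by Sen [24]. It acts on $W'\otimes\mathbb C_p$ through $\mathfrak s\otimes\mathbb C_p$, so it has trace zero there. Its weights are non-negative, so it acts as zero. But some simple ideal of $\mathfrak m$ acts faithfully on $W'$. This contradicts 3.1.2.

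Hence $\int\delta_w>0$. This integral is a $1$-Lipschitz function of $w$, and the primitive vectors form a compact set. So it is bounded below by some $2c>0$. Since $0\le\delta_w\le1$, the lemma follows. ∎

**4.1.4.** *Proof of Theorem B.* By 4.1.2 and 4.1.3, every exceptional point is $(N,c)$-constrained for all $N=p^n\ge c^{-4}$. Let $C$ be the constant of 2.3.3. Choose the smallest such $N$ with $\log N\ge C(h+\log\Delta)$. Then $\log N=O(h)$, and 2.3.3 gives the required hypersurface. ∎

If $B$ is a curve, this hypersurface meets $B$ in a Galois stable set of at most $e^{Ch}$ points. This gives the corollary in 0.3.

### 4.2. Descent through subvarieties

**4.2.1.** *Theorem. — Situation as in 1.1.1, with $\mathcal A[3]$ constant. For every $h\ge1$ there is a collection of at most $e^{Ch}$ irreducible subvarieties of $B$, each of size at most $e^{Ch}$, with the following property. Every $y\in B(\overline{\mathbb Q})$ with $\operatorname{ht}(x(y))\le h$ lies on a member $Z$ for which one of the following holds:*

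*(i) $\dim Z=0$;*

*(ii) $\dim Z>0$, and there is a prime $p$ such that $H_{\mathcal A_y,p}$ surjects onto $M_{y'}^{\rm ad}\otimes\mathbb Q_p$ for every $y'\in Z'$ above $y$.*

*Proof.* Start with $B$. Suppose that the collection contains a variety $Z$ of positive dimension and size at most $\Delta$, where we take $\Delta\ge e^h$.

We have $\log(D_0DD^\sharp)\le\Delta^C$ by (3.2.2.1). Let $C_1$ be a large constant. By Chebyshev's estimates, there is a prime $p\nmid D_0DD^\sharp$ with
$$\Delta^{C_1}\le p\le2\Delta^{C_1}.$$
Apply 2.3.3 with $N=p$ and with the constant $c$ of 3.2.3. For $C_1$ large, its height condition holds at all points of height at most $h$.

We obtain a non-zero $Q$ of size at most $\Delta^C$. By 3.2.3, it vanishes at every point of $Z$ of height at most $h$ for which (ii) fails. Add the components of $Z\cap\{Q=0\}$ to the collection. By 2.1.2 there are at most $\Delta^C$ of them, each of size at most $\Delta^C$.

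The process ends after at most $\dim B$ rounds, which gives the stated bounds. For a given $y$, take a member of smallest dimension that contains $y$. ∎

**4.2.2.** We recall two facts about the Mumford–Tate conjecture for an abelian variety $A$.

(a) The groups $H_{A,p}$ and $G_A\otimes\mathbb Q_p$ have the same connected centre (Vasiu [27]; Ullmo and Yafaev [26]).

(b) If $H_{A,p}=G_A\otimes\mathbb Q_p$ for one prime $p$, then this holds for all primes (Larsen and Pink [14]).

**4.2.3.** *Proof of Theorem A.* Cover the fine moduli scheme $\mathcal A_{g,3}$ over $\mathbb Q$ by finitely many irreducible affine open subsets $B$ as in 1.1.1. Faltings' comparison of $h_F$ with a projective height [11] gives, on each of them,
$$\operatorname{ht}(x(y))\le C\max\big(1,h_F(\mathcal A_y)\big).$$
Apply 4.2.1 with $Ch$ in place of $h$. The members of dimension $0$ form a Galois stable set of at most $e^{Ch}$ geometric points. It remains to show that the conjecture holds for $A=\mathcal A_y$ if $G_A^{\rm ad}$ is $\mathbb Q$-simple and $y$ satisfies 4.2.1(ii).

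In that case $M=M_{y'}$ is non-trivial. Otherwise a finite cover of a component of $Z'(\mathbb C)$ would have a non-constant holomorphic map to Siegel space, which is isomorphic to a bounded domain.

By (3.1.1.1), the homomorphism $G_A\to M^{\rm ad}$ is surjective. As $G_A^{\rm ad}$ is $\mathbb Q$-simple, it induces an isomorphism $G_A^{\rm ad}\cong M^{\rm ad}$. Hence $H_{A,p}$ surjects onto $G_A^{\rm ad}\otimes\mathbb Q_p$, and so it contains $G_A^{\rm der}\otimes\mathbb Q_p$. Now apply 4.2.2. ∎

### 4.3. Complements

**4.3.1.** *Remark.* — The exponential bound in Theorem B cannot be replaced by a subexponential one. In the Legendre family, consider the curves that are $2^n$-isogenous to a fixed CM curve. They give at least a constant multiple of $2^n$ exceptional points, and all of these have height $O(n)$.

**4.3.2.** *Remark.* — Suppose that $\operatorname{End}(A)=\mathbb Z$. Then $H_1(A,\mathbb C)$ is a tensor product of irreducible representations of the simple factors of $G_A^{\rm der}\otimes\mathbb C$. The Hodge cocharacter has only two weights, so it is non-trivial on exactly one of these factors. Every $\mathbb Q$-simple factor of $G_A^{\rm ad}$ receives a non-trivial component of this cocharacter. Hence $G_A^{\rm ad}$ is $\mathbb Q$-simple, as claimed in 0.2.

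Suppose in addition that $A$ is principally polarized and violates the Mumford–Tate conjecture. The group $A[2^n]$ has at least $2^{ng(g+1)/2}$ maximal isotropic subgroups. The quotients by them are principally polarized counterexamples, of height at most $h_F(A)+\frac{ng}2\log2$. They are pairwise non-isomorphic, because two isogenies of the same degree from $A$ to a given variety agree up to sign.

So for large $h$, the number of principally polarized counterexamples with $\operatorname{End}(A)=\mathbb Z$ and height at most $h$ is either zero, or lies between $c\,e^{(g+1)h}$ and $e^{Ch}$ for some $c>0$.
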